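\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jv}[1]{\langle #1\rangle}
\newcommand{\Tt}{\tilde\Theta}
\newcommand{\mt}{\tilde m}
\newcommand{\zt}{\tilde z}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}

\begin{document}
\title{Hydrodynamic limit to the planar rarefaction wave with vacuum for the hard-sphere Boltzmann equation: large data and a nearly optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A half-space of hard-sphere gas is released into vacuum. We construct global planar weak solutions of the Boltzmann equation, and prove that every solution in this class converges to the centered rarefaction wave with vacuum of the Euler equations. The error in self-similar variables is at most $(\e/t)^{1/2}$ times a power of $\log(t/\e)$, where $\e$ is the Knudsen number. The data contain a true vacuum, need no preparation, and may carry an arbitrarily large perturbation of finite entropy. The result is thus both a hydrodynamic limit, uniform for large times, and a large-data asymptotic stability theorem. For the velocity the rate is optimal up to the logarithm, because part of the gas permanently moves faster than the Euler front. The proof uses a relative entropy in the mass coordinate of the kinetic solution, a scale-invariant bound for the entropy flux, and a weighted estimate of the number of collisions near the front.
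\end{abstract}

\section{Introduction and Main Result}

This paper concerns the expansion of a gas of hard spheres into vacuum. For planar flows the Boltzmann equation is
\begin{equation}\label{B}
\p_tf+v_1\p_xf=\frac1\e Q(f,f),\qquad t>0,\ x\in\R,\ v\in\R^3,
\end{equation}
where $f\ge0$ is the distribution function, $\e>0$ is the Knudsen number, and
\[
Q(f,f)=\iint|v-v_*|(f'f'_*-ff_*)\,d\sigma dv_*,\qquad v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
Measures on the unit sphere are normalized to have mass one. Put $F=ff_*$, $F'=f'f'_*$ and $d\mu=|v-v_*|\,d\sigma dvdv_*$. The measure $\mu$ is invariant under the involution $(v,v_*,\sigma)\mapsto(v',v'_*,\frac{v-v_*}{|v-v_*|})$. The density, longitudinal momentum, normal stress and $H$-function are
\[
\rho=\int f\,dv,\quad j=\rho u=\int v_1f\,dv,\quad \Pi=\int(v_1-u)^2f\,dv,\quad\eta=\int f\log f\,dv .
\]
The collision rate, entropy dissipation and relative entropy are
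\[
N=\int F\,d\mu,\quad D=\frac14\int(F'-F)\log\frac{F'}F\,d\mu,\quad H(f|M)=\int\Big(f\log\frac fM-f+M\Big)dv .
\]

As $\e\to0$, one expects $f$ to approach a Maxwellian
\[
M[\rho,u,\theta]=\rho(2\pi\theta)^{-3/2}e^{-|v-ue_1|^2/(2\theta)}
\]
whose parameters solve the Euler equations
\begin{equation}\label{Euler}
\begin{cases}
\rho_t+(\rho u)_x=0,\\
(\rho u)_t+(\rho u^2+\rho\theta)_x=0,\\
(\rho u^2+3\rho\theta)_t+(\rho u^3+5\rho\theta u)_x=0 .
\end{cases}
\end{equation}
Take vacuum in $x<0$ and a uniform gas in $x>0$. By scaling and Galilean invariance we may assume that the gas is in the state $M_+=M[1,0,\frac35]$, whose sound speed is one. The Riemann solution is the centered 3-rarefaction wave
\begin{equation}\label{wave}
(\rho^r,u^r,\theta^r)(\xi)=\big(\zeta^3,\,3\zeta-3,\,\tfrac35\zeta^2\big),\qquad \zeta(\xi)=\min\Big\{1,\frac{(\xi+3)_+}4\Big\},\quad\xi=\frac xt .
\end{equation}
We write $M^r=M[\rho^r,u^r,\theta^r]$, with $M^r=0$ for $\xi\le-3$.

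For the Navier--Stokes equations, the inviscid limit to a rarefaction wave with vacuum was obtained by Huang--Li--Wang \cite{HLW} for isentropic flow and by Li--Wang--Wang \cite{LWW} for temperature-dependent transport coefficients. Hou--Liu--Wang--Xu \cite{HLWX} treated three dimensions, uniformly in time, with small periodic perturbations. These works replace the vacuum by a small positive density and construct solutions close to a smoothed wave. The temperature dependence of their coefficients comes from the Chapman--Enskog expansion of the Boltzmann equation. That expansion loses its validity at vacuum, where the mean free path is infinite. The underlying question is therefore whether the kinetic equation itself selects \eqref{wave}.

Away from vacuum, the Euler limit of the Boltzmann equation is classical for smooth flows \cite{Ni,Ca,GJJ}. Rarefaction waves were studied by Liu--Yang--Yu--Zhao \cite{LYYZ} and Xin--Zeng \cite{XZ}, shocks by Yu \cite{Yu}, and composite Riemann solutions by Huang--Wang--Wang--Yang \cite{HWWY} and Choe--Kang--Kim \cite{CKK}. These are perturbative results, which need the density and the temperature to stay positive. For the large solutions of DiPerna--Lions \cite{DL1,DL2}, the relative entropy method meets an uncontrolled cubic moment; see \cite{SR}, and \cite{Al} for a conditional result on the BGK model. Large planar solutions have been constructed by means of Bony's functional \cite{Bo}, by Cercignani \cite{Ce}, Biryuk--Craig--Panferov \cite{BCP} and Wynter \cite{Wy}, under various assumptions on the kernel. We know of no published convergence result for \eqref{B} and \eqref{wave}.

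We now describe the data and the solutions. A datum $f_0\ge0$ has \emph{size at most $\delta$} if
\begin{equation}\label{size}
\int_0^\infty H(f_0|M_+)\,dx+\int_{-\infty}^0\int\Big(1+|v|^2+\frac{x^2}{\delta^2}+\log^+f_0\Big)f_0\,dvdx\le\delta .
\end{equation}
The Riemann datum $M_+\mathbf 1_{x>0}$ satisfies this for every $\delta>0$. Any datum for which the integrals are finite satisfies it for large $\delta$. Set
\begin{gather*}
\F(t)=\int_\R\big(H(f|M_+)-\mathbf 1_{x<0}\big)dx,\\
\mathcal N(t)=\int_0^\infty H(f|M_+)\,dx+\int_{-\infty}^0\int(1+x^2+|v|^2+|\log f|)f\,dvdx .
\end{gather*}

\begin{Def}\label{adm}
A distributional solution $f\ge0$ of \eqref{B} is \emph{admissible} if the following hold for all finite $T$ and $L$.
\begin{itemize}
\item[(a)] $f\in C([0,T];L^1((-\infty,L)\times\R^3))$, $\sup_{t\le T}\mathcal N(t)<\infty$, and $\int_0^T\!\int(1+x_+)^{-2}N\,dxdt<\infty$.
\item[(b)] $\F(T)+\e^{-1}\int_0^T\!\int D\,dxdt\le\F(0)$.
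\item[(c)] $\p_tj+\p_x(\int v_1^2f\,dv+\mathfrak d)=0$, where $\mathfrak d(t)$ is a nonnegative measure whose mass on $(-\infty,L)$ is bounded for $t\le T$.
\end{itemize}
\end{Def}

Condition (b) is the $H$-theorem relative to the far field. Condition (c) is the momentum balance with the defect measure of Lions--Masmoudi \cite{LM}. Local conservation of energy is not assumed.

\begin{Thm}\label{T1}
There are universal constants $C,K$ with the following property. Let $0<\e\le\delta$, and let $f_0$ have size at most $\delta$. Then \eqref{B} has a global admissible solution with datum $f_0$, and every such solution satisfies, for all $t\ge\delta$,
\begin{gather}
\int_{-\infty}^2\int(1+|v|^2)\,|f(t,t\xi,v)-M^r(\xi,v)|\,dvd\xi\le C\Big(\frac\delta t\Big)^{1/2}\log^K\frac{2t}\delta,\label{main1}\\
\int_\R\rho\,|u-u^r(x/t)|^2dx\le C\delta\log^{2K}\frac{2t}\delta .\label{main2}
\end{gather}
\end{Thm}

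\begin{Thm}\label{T2}
For each $W>0$ there is $c_W>0$ such that every admissible solution with datum $M_+\mathbf 1_{x>0}$ satisfies
\begin{equation}\label{low}
\int_{\{u<-W\}}\rho\,|u+W|^2dx\ge c_W\,\e\qquad\text{for all }t\ge\e .
\end{equation}
In particular, for such a solution and all $t\ge\e$,
\[
c_3\,\e\le\int_\R\rho\,|u-u^r(x/t)|^2dx\le C\e\log^{2K}\frac{2t}\e .
\]
\end{Thm}

\begin{Rem}
For the Riemann datum take $\delta=\e$. Then \eqref{main1} gives the hydrodynamic limit at the rate $\e^{1/2}|\log\e|^K$, uniformly for $t\ge h$, for any fixed $h>0$. Convergence also holds for data whose size tends to zero arbitrarily slowly.
\end{Rem}

\begin{Rem}
For fixed $\e$, Theorem \ref{T1} says that the wave attracts arbitrarily large planar perturbations at the rate $t^{-1/2}\log^Kt$.
\end{Rem}

\begin{Rem}
Planar symmetry and the hard-sphere kernel are both used in an essential way. The norms are integral norms, whereas \cite{HLWX} has uniform convergence for its Navier--Stokes solutions. We do not compute $K$, and we claim optimality only for \eqref{main2}.
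\end{Rem}

Here is the plan of the proof. We multiply the relative entropy by the reference temperature, as in Feireisl--Novotn\'y \cite{FN}. This replaces the cubic moment by the entropy flux. We evaluate the wave at the mass coordinate of the kinetic solution. For viscous fluids this is the Lagrangian method of \cite{KMN,VW}; see \cite{FLV} for weights transported by the perturbed flow. The entropy flux then has the homogeneity of the collision operator, and we bound it by $C(\sqrt{ND}+D)$ for arbitrary $f$.

It remains to estimate $N$ with a weight that is singular at the vacuum. We use a weighted variant of Bony's functional, which is effective when the velocities of neighboring particles are not too concentrated. To ensure this we flatten the reference temperature in a growing layer at the front. The entropy controls concentration with a logarithmic gain, and this gain pays for the flattening.

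Throughout, $\jv v=(1+|v|^2)^{1/2}$ and $\|g\|=\int\jv v^2|g|\,dv$. The constants $C,c>0$ are universal unless stated otherwise.

\section{Preliminaries}

\subsection{Rarefaction Wave}

In the mass coordinate $m>0$, the specific volume, velocity, temperature and pressure of \eqref{wave} are
\[
V=z^{-3},\quad U=3z-3,\quad\Theta=\tfrac35z^2,\quad P=\tfrac35z^5,\qquad z(t,m)=\min\{1,(m/t)^{1/4}\}.
\]
The particle $m$ is at $X(t,m)=t(4z-3)$ if $m\le t$, and at $X=m$ if $m\ge t$. We have $\zeta(X/t)=z$, $X_t=U$ and $U_t+P_m=0$. For $m<t$,
\begin{equation}\label{fan}
U_mP=\frac{3\Theta}{4t},\qquad\Theta_t=-\frac\Theta{2t},\qquad P_t=-\frac{5P}{4t}.
\end{equation}

Any Maxwellian $M=M[1/V,U,\Theta]$ has pressure $P=\Theta/V$ and specific entropy $S=\log V+\frac32\log(2\pi e\Theta)$. With $h=H(f|M)$,
\begin{equation}\label{ball}
\Theta h=\frac12\int|v-Ue_1|^2f\,dv+\Theta\eta+\rho\Theta\big(S-\tfrac52\big)+P .
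\end{equation}
If $|U|\le3$ and $\Theta\le1$, then
\begin{equation}\label{elem}
\begin{gathered}
\rho|u-U|^2\le2\Theta h,\qquad(\sqrt\rho-V^{-1/2})^2\le h,\qquad H(f|\rho VM)\le h,\\
\|f-M\|\le C(h+\sqrt{\rho h}).
\end{gathered}
\end{equation}
The first three follow by changing the velocity or the density of $M$ to that of $f$. For the last, use Young's inequality
\[
a|f-M|\le f\log\frac fM-f+M+M(e^a-1-a)
\]
with $a=\vartheta(1+|v-Ue_1|^2/\Theta)$. Optimize in $\vartheta\le\frac14$, and use $1/V\le2\rho+2h$.

\subsection{Ansatz}

Let $k\ge1$ be a constant, to be fixed in Section \ref{sec3}. For $t\ge1$ put
\[
A=\Big(1+\frac{\log t}{2k}\Big)^k,\quad B=\Big(1+\frac{\log t}{2k}\Big)^{k+1},\quad z_*=\Big(\frac At\Big)^{1/6},\quad m_*=tz_*^4 .
\]
Then
\begin{equation}\label{A}
1\le A\le t^{1/2},\quad0\le\frac{tA'}A\le\frac12,\quad A\le m_*\le t,\quad m_*z_*^2=A,\quad1+\int_1^T\frac At\,dt\le2B(T).
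\end{equation}
We keep $U$ and $P$, and flatten the temperature in the layer $m<m_*$:
\[
\mt=\max\{m,m_*\},\quad\zt=z(t,\mt),\quad\Tt=\tfrac35\zt^2,\quad\tilde V=\Tt/P,\quad\tilde M=M[1/\tilde V,U,\Tt].
\]
Let $\tilde S$ be the specific entropy of $\tilde M$. Collisions will be counted with the weight
\[
w(t,m)=\zt^2\mt^{-2}\min\{1,t/m\}.
\]
It is nonincreasing in $m$, and direct computation gives, uniformly in $k$,
\begin{equation}\label{w}
\begin{gathered}
w\le w\mt^2\le\tfrac53\Tt,\qquad t|w_t|+\mt|w_m|\le Cw,\\
\int_0^\infty mw\,dm\le C,\qquad\int_0^\infty\min\{w(t,m),w(t,m')\}\,dm'\le Cw(t,m)\mt .
\end{gathered}
\end{equation}

\subsection{Entropy dissipation inequalities}

In this subsection $f\ge0$ depends on $v$ only, $0<\|f\|<\infty$ and $D<\infty$. Put $r=|v-v_*|$, $\tau=1/\rho$, $s=-\eta/\rho$ and
\[
J=\rho\int(v_1-u)f\log f\,dv=\frac12\iint(v_1-v_{*1})\log\frac f{f_*}\,ff_*\,dvdv_* .
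\]
We often use $\int(\sqrt{F'}-\sqrt F)^2d\mu\le D$.

Replacing $f$ by $af(bv+v_0)$ multiplies $N$, $D$ and $J$ by $a^2b^{-7}$. Let $\nu(v)=\int|v-v_*|f_*dv_*$. Since $\int\nu f=N$, we can in this way make $f$ \emph{normalized}:
\[
\rho=N=1,\qquad\int|v|f\,dv\le1 .
\]
The triangle inequality then gives $\max\{\frac12,|v|-1\}\le\nu\le1+|v|$.

\begin{Lem}\label{L1}
Let $N_1=\iint|v_1-v_{*1}|ff_*\,dvdv_*$. For all $l,V,\Theta>0$,
\begin{gather}
N\le8N_1+4D,\qquad\int_{r>l}F\,d\mu\le\frac{32\rho\Pi}l+4D,\label{iso}\\
\int F\log^+\frac{f'}f\,d\mu\le3N,\label{canc}\\
s-S\le\log\frac\tau V+3\log\frac{N\tau^2}{\sqrt\Theta}+C .\label{gibbs}
\end{gather}
\end{Lem}

\begin{proof}
The set $|\sigma_1|\ge\frac12$ has probability $\frac12$, and $F\le2F'+2(\sqrt F-\sqrt{F'})^2$. The collision involution therefore gives, for $l\ge0$,
\[
\int_{r>l}F\,d\mu\le4\int_{r>l,\ |v_1-v_{*1}|\ge r/2}F\,d\mu+4D .
\]
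This implies \eqref{iso}.

For \eqref{canc} we use the change of variables of \cite{ADVW}. Write $v'=v_*+rbn$ with $|n|=1$. If $(v-v_*)/r$ and $\sigma$ are independent and uniform, then $n$ is uniform and independent of $b$, and $b^2$ is uniform on $[0,1]$. Polar coordinates about $v_*$ give $\int b^4f'f_*d\mu=N$ and $\int F\log b^{-4}d\mu=2N$. Now use $F\log^+(f'/f)\le b^4f'f_*+F\log b^{-4}$.

Finally, $s-\log\tau-3\log(N\tau^2)$ is unchanged by normalization. For normalized $f$, Gibbs' inequality gives $s\le\int|v|f+\log\int e^{-|v|}\le C$.
\end{proof}

The next lemma shows that $f$ lies below a fixed algebraic profile, up to an error controlled by $D$.

\begin{Lem}\label{L2}
There is $C_0\ge1$ such that, for normalized $f$,
\begin{equation}\label{tail}
\int_{\{f>C_0\jv v^{-5}\}}\jv vf\log\frac{2f\jv v^5}{C_0}\,dv\le CD .
\end{equation}
\end{Lem}

\begin{proof}
Fix $v$. Choose $v_*$ with probability density $q(v_*)=|v-v_*|f_*/\nu(v)$, and choose $\sigma$ uniformly. Write $v'=v+\varrho\omega$, with $|\omega|=1$ and $\varrho=(v_*-v)\cdot\omega>0$. The law of $(v_*,\omega)$ is
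\[
4(\varrho/r)\mathbf 1_{\varrho>0}\,q\,dv_*d\omega\le4\cdot\mathbf 1_{\varrho>0}\,q\,dv_*d\omega .
\]
Let $q_\omega$ be the marginal of $q$ in the direction $\omega$, and put
\[
\Psi=q_\omega(v_*\cdot\omega),\qquad I(v_*)=\int\frac{q(y)}{|y-v_*|}\,dy=2\int q_\omega(v_*\cdot\omega)\,d\omega .
\]
The last equality is the back-projection formula for the Radon transform. We claim that the random variables
\[
\frac{\varrho^2\jv{v'}f'}\Psi,\qquad\frac\Psi I,\qquad\frac{I^2}{q\jv{v_*}^2},\qquad\frac{\jv v\jv{v_*}}r,\qquad\frac r\varrho
\]
have expectations bounded by a universal constant.

For fixed $\omega$, the first depends on $v_*$ only through $v_*\cdot\omega$. Its expectation is thus at most
\[
4\int\!\!\int_0^\infty\varrho^2\jv{v+\varrho\omega}f(v+\varrho\omega)\,d\varrho d\omega\le C .
\]
The second has expectation at most $2$. By Jensen's inequality, that of the third is at most $\sup_y\int|y-v_*|^{-2}\jv{v_*}^{-2}dv_*<\infty$. That of the fourth is $\jv v\nu^{-1}\int\jv{v_*}f_*\le C$. That of the fifth is $2$.

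The symmetry $\sigma\mapsto-\sigma$ exchanges $v'$ and $v'_*$. By Markov's inequality there is an event of probability at least $\frac12$ on which all five variables, for both $\sigma$ and $-\sigma$, are at most a universal constant. On this event $\jv{v'}f'$ and $\jv{v'_*}f'_*$ are at most $CI/r^2$. Conservation of energy gives $\jv v\le\jv{v'}\jv{v'_*}$. Hence
\[
\jv vF'\le\frac{CI^2}{r^4}\le\frac{Cq\jv{v_*}^2}{r^4}=\frac{Cf_*\jv{v_*}^2}{\nu r^3}\le\frac{Cf_*}{\jv v^4}.
\]
Write this as $F'\le\frac12C_0f_*\jv v^{-5}$. If $f(v)>C_0\jv v^{-5}$, then on the same event
\[
(F-F')\log\frac F{F'}\ge\frac F2\log\frac{2f\jv v^5}{C_0}.
\]
Integrating against $d\mu$ proves \eqref{tail}.
\end{proof}

Let $\Omega=\{f>C_0\jv v^{-9/2}\}$. On $\Omega$ the logarithm in \eqref{tail} is at least $\log2+\frac12\log\jv v$, so it dominates $c(1+|\log f|)$. Off $\Omega$ we have $\jv vf|\log f|\le C\jv v^{-7/2}\log(2\jv v)$. Thus, for normalized $f$,
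\begin{equation}\label{tail2}
\int_\Omega\jv vf(1+|\log f|)\,dv\le CD,\qquad\int\jv vf|\log f|\,dv\le C(1+D).
\end{equation}

\begin{Lem}\label{L3}
There are $d_0>0$ and a compact family of Maxwellians with the following property. If $f$ is normalized and $D\le d_0$, then some $M$ in the family satisfies
\begin{equation}\label{near}
\int\jv v(\sqrt f-\sqrt M)^2dv\le CD,\qquad\int\jv v\big(|f-M|+|f\log f-M\log M|\big)dv\le C\sqrt D .
\end{equation}
\end{Lem}

\begin{proof}
\textbf{Step 1.} We show that a normalized sequence with $D(f_n)\to0$ has a subsequence converging in $L^1$ to a normalized Maxwellian; compare \cite{Li1}. Let $g_n$ be $f_n$ restricted to $\{f_n\le C_0\jv v^{-5}\}$. By \eqref{tail}, $f_n-g_n\to0$ in $L^1(\jv vdv)$. Along a subsequence, $g_n$ converges weakly to some $g\le C_0\jv v^{-5}$ of mass one.

In the variable $\omega$, a collision exchanges the $\omega$-components of $v$ and $v_*$, and $d\mu=2|(v-v_*)\cdot\omega|\,d\omega dvdv_*$. Since $\int|F'-F|\,d\mu\le2\sqrt{ND}$, we have $\int|g_n'g_{n*}'-g_ng_{n*}|\,d\mu\to0$. The common bound on $g_n$ allows us to drop the weight $|(v-v_*)\cdot\omega|$. Integrating in $v_*$, we obtain
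\[
g_n-(g_n)_\omega\otimes(g_n)^\omega\to0\quad\text{in }L^1(d\omega dv),
\]
where $(g_n)_\omega$ and $(g_n)^\omega$ are the marginals on $\R\omega$ and $\omega^\perp$.

By the Fourier slice theorem, the $\omega$-averages of the squared $L^2$ norms of the two marginals of $g_n-g$ are multiples of $\int|\hat g_n-\hat g|^2|\xi|^{-p}d\xi$, with $p=2$ and $p=1$. These tend to zero, because $\hat g_n\to\hat g$ pointwise and boundedly, and $g_n$ is bounded in $L^2$. By domination the marginals converge in $L^1$. Hence $g_n\to g$ in $L^1(\jv vdv)$, and $g=g_\omega\otimes g^\omega$ for almost every $\omega$.

By continuity of $\hat g$, the law $g$ has independent components in every orthonormal frame. The Kac--Bernstein theorem states that two independent variables whose sum and difference are independent are Gaussian with equal variances. So $g$ is a Maxwellian.

\textbf{Step 2.} Minimize the $L^2$ norm of $\phi=\sqrt f-\sqrt M$ over a compact neighborhood of the set of normalized Maxwellians. By Step 1, if $d_0$ is small the minimum is small and interior. Hence $\phi$ is orthogonal to $\sqrt M\,\mathrm{span}\{1,v,|v|^2\}$.

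Write $|\phi|_*^2=\int\jv v\phi^2$, and expand $\sqrt{F'}-\sqrt F$ in $\phi$, as in \cite{GS}. The Hilbert--Grad coercivity estimate for hard spheres \cite[Chapter 7]{CIP} states that, under this orthogonality, the linear part has $L^2(\mu)$ norm at least $c|\phi|_*$. The quadratic part $\phi'\phi'_*-\phi\phi_*$ has norm at most $C\|\phi\|_{L^2}|\phi|_*$. So $|\phi|_*\le C\sqrt D$. This gives the first estimate in \eqref{near} and the bound on $f-M$.

Off $\Omega$, both $\sqrt f$ and $\sqrt M$ are at most $C\jv v^{-9/4}$. Therefore
\[
|f\log f-M\log M|\le C|\phi|\jv v^{-9/4}\log(2\jv v),
\]
and the Cauchy--Schwarz inequality bounds this part by $C|\phi|_*$. On $\Omega$ we have $M|\log M|\le Cf$, and \eqref{tail2} applies.
\end{proof}

\begin{Prop}\label{P1}
Without any normalization,
\begin{equation}\label{flux}
\int F\Big|\log\frac f{f_*}\Big|d\mu\le C(N+D),\qquad|J|\le C(\sqrt{ND}+D).
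\end{equation}
Moreover, for any $V,\Theta>0$, with pressure $P$ and entropy $S$,
\begin{equation}\label{stress}
G:=\frac\Pi P-1+\frac53\Big(\frac\tau V-1\Big)-\frac23(s-S)\ge-C\Big(\frac{D\tau V}{\sqrt\Theta}\Big)^{1/2}.
\end{equation}
\end{Prop}

\begin{proof}
The inequalities \eqref{flux} are invariant under normalization. The first follows from \eqref{tail2}, and implies the second when $D>d_0$. When $D\le d_0$, use \eqref{near}, the formula $J=\rho\int v_1f\log f-j\eta$, and $J(M)=0$.

For \eqref{stress}, put $d=D/N$, $\hat\tau=\tau/V$ and $\hat r=N\tau^2/\sqrt\Theta$. The Maxwellian with specific volume $\tau$ and entropy $s$ has pressure $p=Pe^y$, where $y=-\frac53\log\hat\tau+\frac23(s-S)$. The ratio $\Pi/p$ is invariant under normalization. If $d\le d_0$, then \eqref{near} and $f\ge M+2\sqrt M\phi$ give $\Pi/p\ge1-C\sqrt d$. We decrease $d_0$ so that this is at least $\frac12$. Then
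\[
G\ge\frac\Pi pe^y-1-y\ge\log\frac\Pi p\ge-C\sqrt d .
\]
For every $d$, \eqref{gibbs} gives $G\ge\hat\tau-2\log\hat r-C$. So if $G<0$, then $\hat r\ge c$ and $\hat\tau+|G|\le C\hat r^{1/3}$. Whether $d\le d_0$ or not, $G<0$ therefore implies
\[
G^2\le Cd\,\hat r^{2/3}\le Cd\,\hat r/\hat\tau=CD\tau V/\sqrt\Theta .\qedhere
\]
\end{proof}

\subsection{Balance laws in the mass coordinate}

\begin{Lem}\label{exist}
Every datum of finite size generates a global admissible solution.
\end{Lem}

The proof is in the appendix. Let $f$ be admissible. Since $\int|Q|\,dv\le2N$, we have $\rho_t+j_x=0$. The mass coordinate
\[
m(t,x)=\int_{-\infty}^x\rho(t,y)\,dy
\]
is continuous, with $m_x=\rho$ and $m_t=-j$. On bounded time intervals, (a) and \eqref{elem} show that $1+m$ is comparable to $1+x_+$. Let $X^f(t,\cdot)$ be the generalized inverse of $m(t,\cdot)$. Functions of $(t,m)$ are evaluated at $(t,m(t,x))$. We write $dm=\rho\,dx$; integrals in $dm$ ignore the set $\{\rho=0\}$.

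We also record a rough bound. The inequality
\[
f\log^-f\le(\tfrac14|v|^2+x^2)f+Ce^{-|v|^2/8-x^2/2}
\]
gives $\mathcal N\le C(1+\F+\int x_-^2\rho\,dx)$. The continuity equation gives $\frac d{dt}\int x_-^2\rho\,dx\le\mathcal N$. By (b) and Gronwall's lemma,
\begin{equation}\label{rough}
\sup_{t\le T}\mathcal N(t)+\frac1\e\int_0^T\!\!\int D\,dxdt\le C(T,\delta).
\end{equation}

\begin{Lem}\label{laws}
Let $t_1<t_2$, and let $\psi(t,m)$ and $\varphi(t,m)$ vanish for large $m$.

(i) If $\psi$ is Lipschitz, then
\begin{equation}\label{ent}
\Big[\int\psi\eta\,dx\Big]_{t_1}^{t_2}+\frac1\e\int_{t_1}^{t_2}\!\!\int\psi D\,dxdt=\int_{t_1}^{t_2}\!\!\int(\psi_t\eta+\psi_mJ)\,dxdt .
\end{equation}

(ii) If $\varphi$ is locally Lipschitz for $m>0$, $\varphi$ and $\varphi_t$ are bounded, and $\varphi_m\ge0$, then
\begin{equation}\label{mom}
\Big[\int\varphi u\,dm\Big]_{t_1}^{t_2}\ge\int_{t_1}^{t_2}\!\!\int(\varphi_tu+\varphi_m\Pi)\,dmdt .
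\end{equation}

(iii) For almost every $m$, $X^f(t_2,m)-X^f(t_1,m)=\int_{t_1}^{t_2}u(t,X^f(t,m))\,dt$.
\end{Lem}

\begin{proof}
(i) Along almost every characteristic, $f$ and $m$ are absolutely continuous, with derivatives $Q/\e$ and $v_1\rho-j$. The function $\psi$ is differentiable at $(t,m(t,x))$ for almost every $(t,x)$ with $\rho>0$. So for Lipschitz $\beta\in C^1$ with $\beta(0)=0$,
\begin{equation}\label{chain}
(\p_t+v_1\p_x)(\psi\beta(f))=\e^{-1}\psi\beta'(f)Q+\big(\psi_t+\psi_m(v_1\rho-j)\big)\beta(f).
\end{equation}
The right side is integrable, since $\int|v_1\rho-j|f\,dv\le N$.Take $\beta_n'(y)=1+\gamma_n(\log y)$, where $\gamma_n$ is the truncation at $\pm n$. Then $b_n(y)=\beta_n(y)/y$ tends to $\log y$, is $1$-Lipschitz in $\log y$, and satisfies $|b_n(y)|\le2+|\log y|$. The flux
\[
\int(v_1\rho-j)\beta_n(f)\,dv=\frac12\iint(v_1-v_{*1})\big(b_n(f)-b_n(f_*)\big)ff_*\,dvdv_*
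\]
converges to $J$, and is dominated by the first integral in \eqref{flux}.

The collision term is $-\frac14\int(F'-F)\Delta_n\,d\mu$, where
\[
\Delta_n=\gamma_n(\log f')+\gamma_n(\log f'_*)-\gamma_n(\log f)-\gamma_n(\log f_*).
\]
On $\{F>F'\}$,
\[
|F'-F||\Delta_n|\le(F-F')\log\frac F{F'}+2F\Big(\log^+\frac{f'}f+\log^+\frac{f'_*}{f_*}\Big),
\]
and a symmetric bound holds on $\{F'>F\}$. By \eqref{canc}, dominated convergence gives \eqref{ent}.

(ii) Suppose first that $\varphi$ is smooth. Put $\Sigma=\int v_1^2f\,dv+\mathfrak d$, and let the index $n$ denote mollification in $x$. Then
\[
\frac d{dt}\int j_n\varphi(t,m_n)\,dx=\int\big(j_n\varphi_t+\varphi_m(\rho_n\Sigma_n-j_n^2)\big)dx .
\]
The determinant $\rho_n\Sigma_n-j_n^2$ is nonnegative, as in \cite{Se}, and its lower limit is at least $\rho\Pi$ almost everywhere. Fatou's lemma gives \eqref{mom}. For general $\varphi$, shift in $m$, mollify, and use Fatou's lemma again.

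(iii) For $\chi\in C_c^\infty(0,\infty)$ we have $\p_t(\rho\chi(m))+\p_x(j\chi(m))=0$. Testing with $x$ gives $\frac d{dt}\int\chi X^fdm=\int\chi u\,dm$.
\end{proof}

\section{Hydrodynamic Limit}\label{sec3}

Let $\e_0\in(0,1)$ be a universal constant, to be fixed below. Divide $t$, $x$ and $\e$ by $\delta/\e_0$, and then translate time by one. We may thus assume that $\e\le\e_0$, that the datum has size at most $1$, and that it is prescribed at $t=1$. Below, $\iint$ denotes integration over $1<t<T$ and over $x$, unless $dm$ is written.

\subsection{The relative entropy}

Put
\[
h=H(f|\tilde M),\qquad E(t)=\int_\R\Tt h\,dx .
\]
Let $\Theta_+=P_+=\frac35$, and let $S_+$ be the specific entropy of $M_+$. By \eqref{ball},
\begin{equation}\label{split}
\begin{aligned}
E={}&\Theta_+\F-\int(\Theta_+-\Tt)\eta\,dx-\int Uu\,dm+\int(P-P_+\mathbf 1_{x>0})\,dx\\
&+\int_0^t\Big(\frac{U^2}2+\Tt\big(\tilde S-\tfrac52\big)-\Theta_+\big(S_+-\tfrac52\big)\Big)dm .
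\end{aligned}
\end{equation}
The integral containing $P$ converges at $-\infty$ because $P\le Cm$ and $\int x_-\rho\,dx<\infty$.

\begin{Lem}\label{REI}
For every $T\ge1$,
\begin{equation}\label{rei}
E(T)+\frac1\e\iint\Tt D\le E(1)+\iint\Tt_mJ+\iint\mathcal R\,dmdt,
\end{equation}
where $\mathcal R=-U_m(\Pi-P)-\Tt_t(s-\tilde S)+P_t(\tau-\tilde V)$.
\end{Lem}

\begin{proof}
Apply (b), \eqref{ent} and \eqref{mom} to the first three terms of \eqref{split}, with $\psi=\Theta_+-\Tt$ and $\varphi=U$. Their increment is at most
\[
-\frac1\e\iint\Tt D+\iint\Tt_mJ-\iint(\Tt_ts+U_tu+U_m\Pi)\,dmdt .
\]
Where $\rho>0$, the time derivative of $P(t,m(t,x))$ is $P_t-P_mj$. Where $\rho=0$, it is nonpositive, since $j=0$ and $P$ is Lipschitz and nonincreasing in $t$. So the fourth term contributes at most $\iint(P_t\tau-P_mu)\,dmdt$.

The last integrand in \eqref{split} vanishes at $m=t$, and its time derivative is $UU_t+\Tt_t\tilde S-\tilde VP_t$. To conclude, use $U_t=-P_m$ and $-\int UP_m\,dm=\int PU_m\,dm$.
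\end{proof}

\subsection{A priori estimates}

\begin{Prop}\label{ape}
There are universal $k$, $\e_0$ and $C$ such that $E(T)\le CB(T)$ for all $T\ge1$.
\end{Prop}

\begin{proof}
In this proof $C$ is independent of $k$ and of the parameters $\kappa,\lambda$ introduced below.

\textbf{Step 1. The initial value.} At $t=1$ we have $\Tt\equiv\Theta_+$ and $\tilde S-S_+=-5\log z$, which is integrable in $m$. By \eqref{size}, $\F(1)\le C$, and
\[
\int(P-P_+\mathbf 1_{x>0})\,dx\le\int_{-\infty}^0m\,dx=\int x_-\rho\,dx\le1 .
\]
Also $\int_0^1u^2dm\le C$, by \eqref{size} for $x<0$ and by \eqref{elem} for $x>0$. Hence \eqref{split} gives $E(1)\le C$.

\textbf{Step 2. The fan $m_*<m<t$.} Here $\Tt=\Theta$, and \eqref{fan} gives $\mathcal R=-\frac{3\Theta}{4t}G$. By \eqref{stress},
\[
\mathcal R\le\frac{C\Theta}t(D\tau z^{-4})^{1/2}\le\frac{\Theta D\tau}{4\e}+\frac{C\e}{z^2t^2},\qquad\int_0^t\frac{dm}{z^2t^2}=\frac2t .
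\]
The derivative $\Tt_m$ equals $\Tt/(2m)$ in this region and vanishes elsewhere. Since $m_*\ge1$, \eqref{flux} gives, for small $\e_0$,
\[
|\Tt_mJ|\le\frac{\Tt D}{4\e}+C\e wN .
\]
For $m>t$ we have $\mathcal R=0$.

\textbf{Step 3. The layer $m<m_*$.} Put $\hat z=z/z_*=(m/m_*)^{1/4}$ and $\hat\tau=\tau/\tilde V$. By \eqref{A}, $\Tt_t=-\beta\Tt/t$ with $\frac16\le\beta\le\frac13$. Thus
\[
\mathcal R=\frac\Tt t\Big(-\frac34\hat z^2\Big(\frac\Pi P-1\Big)+\beta(s-\tilde S)-\frac54(\hat\tau-1)\Big).
\]
We have $N_1\le\rho\sqrt{2\rho\Pi}$ and $\tilde V/(t\sqrt{\Tt})\le C\hat z^{-5}/m_*$. So \eqref{iso} yields
\[
\frac{N\tau^2}{\sqrt{\Tt}}\le C\Big(\hat\tau\frac\Pi P\Big)^{1/2}+C\hat\tau\,tD\tau\,\hat z^{-5}\le C(1+\hat\tau)\Big(1+\hat z^2\frac\Pi P\Big)(1+tD\tau)\hat z^{-5}.
\]
Insert this in \eqref{gibbs}, and absorb the logarithms of $1+\hat\tau$ and $1+\hat z^2\Pi/P$ in the negative terms of $\mathcal R$. This gives
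\[
\mathcal R\le\frac{\Tt D\tau}4+\frac{C\Tt}t\Big(1+\log\frac{m_*}m\Big).
\]
The last term has integral at most $Cm_*z_*^2/t=CA/t$ over the layer.

Steps 1--3 and \eqref{rei} give a universal $C_1\ge1$ such that
\begin{equation}\label{Y}
E(T)+\frac1{2\e}\iint\Tt D\le Y(T):=C_1\Big(1+\int_1^T\frac At\,dt+\e\iint wN\Big).
\end{equation}
By (a), $Y$ is finite and continuous. For a small $\kappa>0$ set
\[
\lambda=\exp(-8C_1\kappa^{-3/2}),\qquad k=48C_1\kappa^{-3/2}.
\]
We may assume that $\lambda\le\min\{\kappa^{5/2},e^{-2}\}$. We work under the a priori assumption
\begin{equation}\label{boot}
Y(t)\le8C_1B(t),\qquad1\le t\le T .
\end{equation}
Since $\log(1/z_*)\ge\frac1{12}\log t$ and $A\le m_*$, it implies
\begin{equation}\label{boot2}
E(t)\le\kappa^{3/2}A\log\frac1{\lambda z_*},\qquad E(t)\le Cm_*(1+\log t).
\end{equation}

\textbf{Step 4. Velocities do not concentrate.} Fix $(t,x)$, and let $m,\mt,\zt,w$ denote the values at this point. For an interval $\mathcal J$ put
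\[
\Gamma(\mathcal J)=\int_\R\int_{\{\bar v_1\in\mathcal J\}}\min\{w,w(t,m(t,y))\}\,f(t,y,\bar v)\,d\bar vdy .
\]
We claim that
\begin{equation}\label{conc}
\Gamma(\mathcal J)\le Cw\mt\,\big(\kappa+\mathbf 1_{|\mathcal J|>\lambda\zt^2}\big).
\end{equation}
For long intervals this follows from \eqref{w}. Let $|\mathcal J|\le\lambda\zt^2$. The points $y$ with $m(t,y)<\kappa\mt$ contribute at most $\kappa w\mt$. At the other points, $\Tt(y)\ge\frac35\kappa^{1/2}\zt^2$.

Put $L=\frac12\log\frac1{\lambda\zt}\ge1$. Young's inequality, relative to the Maxwellian $\rho\tilde V\tilde M$ at $y$, and \eqref{elem} give
\[
\int_{\{\bar v_1\in\mathcal J\}}f(t,y,\bar v)\,d\bar v\le\frac{h(y)}L+\frac{e^L|\mathcal J|}{\Tt(y)^{1/2}}\,\rho(y)\le\frac{h(y)}L+C\kappa\rho(y).
\]
Consequently,
\[
\Gamma(\mathcal J)\le C\kappa w\mt+\frac{CwE}{\kappa^{1/2}\zt^2L}.
\]
Now $\mt\zt^2\ge A(\zt/z_*)^6$ and $L\zt/z_*\ge\frac12\log\frac1{\lambda z_*}$. The first inequality in \eqref{boot2} therefore proves \eqref{conc}.

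\textbf{Step 5. The normal stress.} Let $\varphi(t,m)=-\int_m^\infty w\zt^{-2}dm'$. Then
\[
|\varphi|+t|\varphi_t|\le\varphi^\sharp:=C\mt^{-1}\min\{1,t/m\}.
\]
Since $|U|\le3$, and $U=0$ for $m>t$, \eqref{elem} and \eqref{boot2} give
\[
\int\varphi^\sharp|u|\,dm\le C(1+\log t)+C(E/m_*)^{1/2}\le C(1+\log t).
\]
Truncate the integral defining $\varphi$, apply \eqref{mom}, and remove the truncation by monotone convergence. We get $\iint w\zt^{-2}\rho\Pi\le C(1+\log T)^2$. Put $N^>=\int_{r>\lambda\zt^2}F\,d\mu$. By \eqref{iso} and \eqref{w},
\begin{equation}\label{fast}
\iint wN^>\le C\lambda^{-1}(1+\log T)^2+C\iint\Tt D .
\end{equation}

\textbf{Step 6. The number of collisions.} Consider
\[
\mathcal I(t)=\int_{x>y}\int w(t,m(t,x))\,\mathrm{sgn}(v_1-\bar v_1)\,f(t,x,v)f(t,y,\bar v)\,dvd\bar v\,dxdy .
\]
By \eqref{w}, $|\mathcal I|\le C$. Define
\begin{align*}
a(x,v_1)&=\int_{y<x}\int\mathrm{sgn}(v_1-\bar v_1)f(y,\bar v)\,d\bar vdy,\\
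b(x,v_1)&=w(x)a(x,v_1)-\int_{y>x}\int w(y)\,\mathrm{sgn}(v_1-\bar v_1)f(y,\bar v)\,d\bar vdy,
\end{align*}
where $w(y)=w(t,m(t,y))$ and $t$ is suppressed. Mollify $\mathbf 1_{x>y}$, and differentiate $\mathcal I$ using \eqref{B} and \eqref{chain} for $wf$. The derivative of the mollified indicator gives a nonnegative term, to which Fatou's lemma applies. All other terms converge by (a), since $w$, $w_t$ and $w_m$ are $O((1+x_+)^{-3})$ on $[1,T]$. Hence
\begin{equation}\label{inter}
\iint wN_1\le[\mathcal I]_1^T-\iint\!\!\int\Big(w_taf+w_m(v_1\rho-j)af+\frac1\e bQ\Big)dv .
\end{equation}

Since $|a|\le m$, the term with $w_t$ is at most $C\log T$. If $\mathcal J$ is the interval between two values of $v_1$, the corresponding differences of $wa$ and of $b$ are at most $2\Gamma(\mathcal J)$. By \eqref{w} and \eqref{conc},
\begin{align*}
\Big|w_m\int(v_1\rho-j)af\,dv\Big|&=\frac{|w_m|}2\Big|\int_{\R^6}(v_1-v_{*1})(a-a_*)ff_*\,dvdv_*\Big|\\
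&\le Cw(\kappa N+N^>).
\end{align*}
A collision changes each velocity by at most $r$. The Cauchy--Schwarz inequality thus gives
\begin{align*}
\frac1\e\Big|\int bQ\,dv\Big|&=\frac1{4\e}\Big|\int(F'-F)(b'+b'_*-b-b_*)\,d\mu\Big|\le\frac C\e w\mt\sqrt D\,(\kappa^2N+N^>)^{1/2}\\
&\le\frac w{32}(N+\kappa^{-2}N^>)+\frac{C\kappa^2}{\e^2}\Tt D .
\end{align*}
Combine these bounds with \eqref{inter}, \eqref{fast} and $N\le8N_1+4D$. If $\kappa$ is small and $\e\le\kappa^2$, the multiples of $\iint wN$ on the right can be absorbed, and
\begin{equation}\label{count}
\e\iint wN\le\frac{C\kappa^2}\e\iint\Tt D+\frac{C\e}{\kappa^2\lambda}(1+\log T)^2 .
\end{equation}

\textbf{Step 7. Closing the estimate.} By \eqref{A}, \eqref{Y} and \eqref{count},
\[
Y(T)\le2C_1B(T)+C\kappa^2Y(T)+C\e\kappa^{-2}\lambda^{-1}(1+\log T)^2 .
\]
Fix $\kappa$ so that $C\kappa^2\le\frac12$. This fixes $\lambda$ and $k$. Then choose $\e_0\le\kappa^2$ so small that the last term is at most $C_1B(T)$ for all $T\ge1$. We obtain $Y(T)\le6C_1B(T)$, which improves \eqref{boot}. Since $Y$ is continuous and $Y(1)=C_1$, the bound holds for all $T$.
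\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Existence is Lemma \ref{exist}. It remains to return to the Eulerian coordinate. The parameters $k$ and $\e_0$ are now fixed, so $B(T)\le CT^{1/6}$. Let $T\ge1+\e_0$ and $B=B(T)$.

At $t=1$, \eqref{size} and \eqref{elem} give $|m(1,x)-x|\le C(1+\sqrt x)$ for $x\ge0$. They also give $m(1,0)\le1$ and $\int x_-^2\rho\,dx\le1$. Hence the $L^2(0,\ell)$ norm of $X^f(1)-X(1)$ is at most $C\ell$ for $\ell\ge1$. By Lemma \ref{laws}(iii), $X_t=U$ and Proposition \ref{ape},
\begin{equation}\label{disp}
\|X^f(T)-X(T)\|_{L^2(0,\ell)}\le C\ell+\int_1^T\sqrt{2E}\,dt\le C\ell\sqrt B,\qquad\ell\ge T .
\end{equation}
If $\ell=m(T,2T)>4T$, then $X-X^f\ge\ell/4$ on $(3\ell/4,\ell)$, and \eqref{disp} forces $\ell\le CB$. So in all cases $m(T,2T)\le CT$.

The function $u^r$ is Lipschitz, and $U=u^r(X/T)$. For $m>CT$, both $U$ and $u^r(X^f/T)$ vanish. Therefore
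\begin{equation}\label{vel}
\int\rho|u-u^r(x/T)|^2dx\le4E(T)+CT^{-2}\|X^f(T)-X(T)\|^2_{L^2(0,CT)}\le CB .
\end{equation}

Next put
\[
\M(z)=M[z^3,3z-3,\tfrac35z^2],\qquad\M^\flat(z)=\min\{1,(z/z_*)^2\}\,\M(z).
\]
Then $\|\p_z\M\|+\|\p_z\M^\flat\|\le Cz^2$. Write $z=z(T,m(T,x))$ and $\zeta=\zeta(x/T)$.

Where $m\ge m_*$ we have $\M^\flat(z)=\tilde M$. Where $m<m_*$, \eqref{elem} shows that both $\|f\|$ and $\|\M^\flat(z)\|$ are at most $C(\rho+h)$. Using \eqref{elem} and $\int_0^{CT}\Tt^{-1}dm\le CT$, we find
\[
\int_{-\infty}^{2T}\|f-\M^\flat(z)\|\,dx\le C\big(m_*+z_*^{-2}E+\sqrt{TE}\big)\le C\sqrt{TB}.
\]
Computing the area between two monotone graphs in two ways, and using \eqref{disp}, gives
\begin{align*}
\int\|\M^\flat(z)-\M^\flat(\zeta)\|\,dx&\le C\int|z^3-\zeta^3|\,dx\\
&=C\int_0^T|X^f-X|\,\frac{3\,dm}{4Tz}\le C\sqrt{TB}.
\end{align*}
Finally, $\int\|\M^\flat(\zeta)-\M(\zeta)\|\,dx\le CTz_*^4=Cm_*$. Adding these estimates,
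\begin{equation}\label{L1est}
\int_{-\infty}^{2T}\|f(T,x)-M^r(x/T)\|\,dx\le C\sqrt{TB}.
\end{equation}

The elapsed time is $T-1\ge\e_0$, which is comparable to $T$. Replacing $x/T$ by $x/(T-1)$ changes $\zeta$ by $O(1/T)$, on an interval of length $O(T)$ that carries mass $O(T)$. So \eqref{vel} and \eqref{L1est} survive this replacement. Undoing the scaling gives \eqref{main1} and \eqref{main2}, with $K=(k+1)/2$. \qed

\section{Lower bound for the convergence rate}

The idea is that some fast particles escape before their first collision, and that the pressure behind the leading gas can only accelerate it.

\medskip
\noindent\textbf{Proof of Theorem \ref{T2}.} By scaling let $\e=1$. The datum is again prescribed at $t=0$. Along almost every characteristic,
\[
f(1,x+v_1,v)\ge f_0(x,v)\exp\Big(-\int_0^1\nu(t,x+tv_1,v)\,dt\Big).
\]
Consider the set of $(x,v)$ with $0<x<1$ and $|v+(W+3)e_1|<1$. On it $f_0$ is bounded below, and $x+v_1\le-W-1$. By \eqref{rough}, the mean of $\int_0^1\nu\,dt$ over this set is bounded in terms of $W$ alone. Jensen's inequality gives $m_0=m_0(W)>0$ such that
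\[
X^f(1,m)\le-W-1\qquad\text{for }0<m<m_0 .
\]

Let $\chi(m)=(m_0-m)_+$ and $\mathcal P(t)=\int\chi u\,dm$. By \eqref{mom} with $\varphi=-\chi$, the function $\mathcal P$ is nonincreasing. Since $X^f(0,m)\ge0$, Lemma \ref{laws}(iii) gives, for $t\ge1$,
\[
\mathcal P(t)\le\int_0^1\mathcal P(t')\,dt'\le-(W+1)\int\chi\,dm .
\]
Thus $\int\chi(u+W)\,dm\le-\int\chi\,dm$. By the Cauchy--Schwarz inequality,
\[
\int_{\{u<-W\}}|u+W|^2dm\ge\frac{(\int\chi\,dm)^2}{\int\chi^2dm}=\frac34m_0 .
\]
This is \eqref{low}. The two-sided estimate follows from $u^r\ge-3$ and \eqref{main2} with $\delta=\e$. \qed

\subsection{Appendix: Proof of Lemma \ref{exist}}

We use the DiPerna--Lions approximation
\[
\p_tf_n+v_1\p_xf_n=\e^{-1}(1+\rho_n/n)^{-1}Q_n(f_n,f_n).
\]
The kernel of $Q_n$ is $r$ times smooth cut-offs in $r$ and in the deviation angle, which increase to $1$. Let $N_n$ and $D_n$ be the collision rate and dissipation of this equation, including the factor $(1+\rho_n/n)^{-1}$. We quote the following from \cite{DL1,DL2}; see also \cite[Chapter 5]{CIP}, and \cite{Li2} for data of infinite mass.
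\begin{itemize}
\item For positive Schwartz data whose logarithm grows at most polynomially, there is a unique smooth, rapidly decaying solution. It satisfies the local conservation laws and the entropy identity.
\item Suppose that the data converge in $L^1_{\rm loc}$. Suppose also that $\int(1+|v|^2+|\log f_n|)f_n\,dv$ is bounded in $L^\infty_{\rm loc}(dt;L^1_{\rm loc}(dx))$, and that $D_n$ is bounded in $L^1_{\rm loc}$. Then a subsequence converges weakly in $L^1_{\rm loc}$, at each time, to a renormalized (equivalently, mild) solution $f$. Averages against bounded functions of $v$ converge strongly, and the dissipation is lower semicontinuous.
\end{itemize}

Restrict $f_0$ to $x<n$, extend it by the reflection $(x,v_1)\mapsto(2n-x,-v_1)$, and regularize it symmetrically. Define $\F_n$ and $\mathcal N_n$ by integrating over $x<n$ only. We choose the regularization so that $\F_n(0)\to\F(0)$ and $\mathcal N_n(0)$ is bounded. By uniqueness $f_n$ is symmetric. The conservation laws and the entropy identity therefore give
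\[
\F_n(t)+\frac1\e\int_0^t\!\!\int_{x<n}D_n\,dxdt'=\F_n(0).
\]
The proof of \eqref{rough} applies, uniformly in $n$. Hence we obtain a limit $f$ with $\mathcal N$ locally bounded.

Condition (b) follows by lower semicontinuity. On $x<0$, one writes the integrand of $\F$ as $H(f|e^{-|x|}M_+)-e^{-|x|}-|x|\rho$; the integral of the last term converges by the bound on the second moment. Condition (c) holds with $\mathfrak d$ equal to the weak limit of $\int v_1^2f_n\,dv$ minus $\int v_1^2f\,dv$, which is nonnegative.

It remains to bound the collision rate. Let $\chi(x)$ be either a smooth cut-off of $(-\infty,1]$, or a translate of a fixed bump function to a point of $(1,\infty)$. Take $n$ large enough that $\chi$ is supported in $x<n$. Differentiate
\[
\int\chi(x)\chi(y)\,\mathrm{sgn}(x-y)\,\mathrm{sgn}(v_1-\bar v_1)\,f_n(x,v)f_n(y,\bar v)\,dvd\bar vdxdy .
\]
The mass and energy on the support of $\chi$ are bounded, uniformly in $n$ and in the translate. Integrating over $(0,T)$, we get
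\[
\iint\chi^2N_1(f_n)\le C+C\iint\chi\sqrt{D_nN_n}\le C+C\Big(\iint\chi^2N_n\Big)^{1/2},
\]
where $C$ now depends on $T$, $\e$ and $\delta$. For large $n$ the angular cut-off equals $1$ on a set of probability at least $\frac34$. The proof of \eqref{iso} then gives $N_n\le C(N_1(f_n)+D_n)$. Hence $\iint\chi^2N_1(f_n)\le C$.

By the convergence of velocity averages and Fatou's lemma, the same bound holds for $f$. By \eqref{iso}, $\iint\chi^2N(f)\le C$. Summing over integer translates gives the last condition in (a). In particular the gain and loss terms are integrable on $(0,T)\times(-\infty,L)\times\R^3$. The mild solution is therefore a distributional solution, and it is continuous in time as required. \qed

\end{document}
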